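\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{invariant}{Invariant}
\newtheorem{definition}{Definition}
\newcommand{\CH}{\textsc{Credit Harmonic}}
\newcommand{\opt}{\textsc{opt}}
\newcommand{\A}{\mathcal{A}}

\title{Beating fixed proportions in online bin packing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Online bin packing asks us to place items of size at most 1, one at a time and irrevocably, into as few unit bins as possible. We give a deterministic algorithm with asymptotic competitive ratio $1.56$. The best previous upper bound was $1.57821\ldots$ and the best lower bound is $1.54278\ldots$, so this closes more than half of the gap. The proof can be checked by hand.

The algorithm differs from earlier Harmonic-type algorithms in two ways. First, the fraction of items in $(1/3,1/2]$ that wait for a larger partner is not fixed, but depends on the items of size at most $1/6$ seen so far. Second, items larger than $1/2$ are divided among several independent matchings. Finally, we prove a lower bound of $1.5457$ for all algorithms that, like ours, decide what fits together from finitely many size classes.
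\end{abstract}

\section{Introduction}

An instance of online bin packing is a list $\sigma$ of \emph{items} with sizes in $(0,1]$. An algorithm sees the items one at a time and must put each of them into a \emph{bin} of capacity 1 before it sees the next. Items are never moved. Let $\A(\sigma)$ be the number of bins that algorithm $\A$ uses, and let $\opt(\sigma)$ be the least number of bins that can hold $\sigma$. We measure $\A$ by its \emph{asymptotic competitive ratio}
\[
\limsup_{n\to\infty}\ \sup\left\{\A(\sigma)/n : \opt(\sigma)=n\right\},
\]
and we omit the word asymptotic from now on.

The \textsc{Harmonic} algorithm of Lee and Lee~\cite{LL} cuts $(0,1]$ into intervals, called \emph{types}, and gives each type its own bins. Its ratio approaches $1.691$. The main loss is in bins that hold a single item slightly larger than $1/2$, and later algorithms try to use the rest of these bins.

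\begin{definition}
An item is \emph{large} if its size is in $(1/2,1]$, \emph{medium} if it is in $(1/3,1/2]$, \emph{small} if it is in $(1/6,1/3]$, and \emph{fine} if it is in $(0,1/6]$. Fine items of size at most $1/42$ are called \emph{sand}.
\end{definition}

Only fine items can share a bin with both a large and a medium item.

\paragraph{Algorithms with fixed proportions}
In the \textsc{Super Harmonic} framework of Seiden~\cite{Seiden}, a fixed fraction of the items of each type is colored red. Red items are packed sparsely, in the hope that a larger item will join them. Seiden obtained a ratio of $1.58889$ in this way.

Ramanan et al.~\cite{RBLL} showed that such algorithms cannot beat $19/12$. The reason is as follows. Let $\alpha$ be the red fraction of the items just above $1/3$. If each optimal bin holds such an item, an item just above $1/2$, and sand, then the algorithm needs $1+(1-\alpha)/2+1/6$ bins per optimal bin. If each optimal bin holds such an item and its complement, and the two types are not combined, then it needs $1+(1+\alpha)/2$. The average of these values is $19/12$.

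Heydrich and van Stee~\cite{HvS} passed this barrier by combining medium and large items according to their exact sizes. They reached $1.5813$, and proved a lower bound of $1.5762$ for their framework, which still has fixed red fractions. Balogh et al.~\cite{AH} reached $1.57829$ with \textsc{Advanced Harmonic}, and Martin~\cite{Martin} recently tuned its parameters to obtain $1.5782147\ldots$. The upper bounds in \cite{AH,HvS,Martin,Seiden} all rely on computer calculations.

\paragraph{Our contribution}
We present an algorithm, \CH, that uses at most $1.56\,\opt(\sigma)+O(1)$ bins on every input (Theorem~\ref{thm:main}).

The first of the two inputs above calls for many red medium items and the second for few. They differ in that only the first contains fine items. If the fine items come before the medium items, the algorithm knows of them in time and can raise $\alpha$. If they come afterwards, it can put them next to pairs of medium items at no cost. We handle all arrival orders with one \emph{account}. Fine items pay into it, and a medium item is packed with a high red fraction only if it can draw on it. Otherwise, the medium item is packed with a low red fraction, and room is reserved beside such pairs for later fine items.

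Our second change concerns the large items. If each of them takes any partner that fits, they may all be spent on one kind of partner while another kind stays unmatched. We therefore divide them in advance among five \emph{pools}, each with its own kinds of partners. If a partner is left over in one of the first three pools, the number of bins is at most $1.56$ times the total size of the items, up to a constant. The remaining cases need only three weighting functions, the last two with one parameter.

We do not determine the optimal ratio, which is now known to lie between $1.54278$ and $1.56$. We do show that no algorithm that reserves space by types can beat $490/317>1.5457$, however it adapts to the input (Theorem~\ref{thm:lb}).

\paragraph{Related results}
\textsc{First Fit} has ratio $1.7$~\cite{JDUGG}. Yao~\cite{Yao} gave an upper bound of $5/3$ and a lower bound of $3/2$. The lower bound was later raised to $1.54014$~\cite{Vliet}, to $1.54037$~\cite{BBG}, and by Balogh et al.~\cite{LB} to $1.54278$.

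Several of our tools are borrowed. Types and red items go back to~\cite{LL,RBLL}. Choosing a weighting function according to the smallest unmatched red item follows~\cite{HvS,Seiden}. From~\cite{AH} we take the notion of a container, the use of several container sizes per type (also for sand), and the way in which two matched containers split the cost of their bin in Section~\ref{sec:k5}. Our lower bound is a non-adaptive version of the construction in~\cite{LB}.

\section{The \CH{} framework}

\paragraph{Types and containers}
Let $V$ be the set of numbers in $(0,1]$ that are multiples of $1/400$, of $1/27$ or of $1/14$. Sand forms one type. The other types are the intervals $(t',t]$ into which $(1/42,1]$ is cut by the numbers $v/j$, where $v\in V$ and $j$ is a positive integer. There are finitely many types.

A \emph{container} is a part of a bin that is reserved for items of one type. Its size $v\in V$ is called its \emph{space}, and will always be at least $0.23$. Define
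\[
q_v(x)=\begin{cases}\lfloor v/x\rfloor & \text{if } x>1/42,\\ (v-1/42)/x & \text{if } x\le 1/42,\end{cases}
\qquad
\mu(x)=\begin{cases}1 & \text{if } x>1/42,\\ x & \text{if } x\le 1/42.\end{cases}
\]
We think of $q_v(x)$ as the number of items of size $x$ in a full container, and we call $\mu(x)$ the \emph{measure} of an item. The product $\mu(x)q_v(x)$ is constant on each type. If an item of this type does not fit into a container, then the items already there have at least this total measure.

A \emph{kind} of container consists of a space and a role. The role determines where a new container is placed. Let $v_1=2/7$ and $v_2=0.23$.
\begin{itemize}
\item A \emph{plain} container gets a bin to itself.
\item A \emph{host} or \emph{guest} belongs to one of the pools $1,\dots,5$. It is \emph{unmatched} while it is alone in its bin. A new host joins any unmatched guest of its pool such that their spaces add up to at most 1, and a new guest joins an unmatched host in the same way. If there is no such partner, the container gets a new bin. (Guests play the part of red items.)
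\item A \emph{debt container of level} $i\in\{1,2\}$ has space $1-v_i$ and gets a new bin. This bin is \emph{vacant} until it receives a tenant.
\item A \emph{tenant of level} $i$ has space $v_i$ and is placed in a vacant bin of level $i$.
\end{itemize}

\paragraph{Modes and rates}
Each item is packed in one of the modes \emph{normal}, \emph{debt}, \emph{repay-1} and \emph{repay-2}. Its mode and its size $x$ determine a \emph{rate} $\rho_j(x)\ge0$ for each kind $j$. This is the number of containers of kind $j$ that we plan to open per item. If $v(j)$ is the space of kind $j$, we require that $\rho_j(x)=0$ for $x>v(j)$, and that
\begin{equation}\label{eq:rates}
\sum_j \rho_j(x)\,q_{v(j)}(x)=1 .
\end{equation}
Debt containers have positive rates only in mode debt, and tenants of level $i$ only in mode repay-$i$. The other parameters are a \emph{credit} $c(x)\ge0$ for fine items and a \emph{price} $d(x)\in[0,1)$ for medium items.

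The algorithm keeps a \emph{balance} $D$. For each type and mode separately, it also keeps two counters $S_j$ (sent) and $T_j$ (target) and at most one open container for each kind $j$. All numbers start at 0. An item of size $x$ is packed as follows.
\begin{enumerate}
\item Choose the mode.
\begin{itemize}
\item A fine item gets mode repay-$i$ if there is a vacant bin, where $i$ is the smallest level of such a bin. Otherwise it gets mode normal, and $D$ increases by $c(x)$.
\item A medium item gets mode normal if $D\ge d(x)$, and then $D$ decreases by $d(x)$. Otherwise it gets mode debt.
\item A small or large item gets mode normal.
\end{itemize}
The remaining steps use the counters and containers of this type and mode.
\item Increase each $T_j$ by $\mu(x)\rho_j(x)q_{v(j)}(x)$. Choose a kind $j$ with $S_j<T_j$ and increase $S_j$ by $\mu(x)$.
\item Put the item into the open container of kind $j$ if there is one and the item fits. Otherwise close that container, if any, and put the item into a new container of kind $j$, placed according to its role.
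\end{enumerate}

\subsection{Properties of the framework}

Throughout, $O(1)$ denotes a constant that does not depend on the input.

\begin{lemma}\label{lem:count}
The algorithm produces a valid packing. The number of containers of any kind $j$ is at most the sum of the rates $\rho_j$ of all items, plus $O(1)$.
\end{lemma}
\begin{proof}
Fix a type and a mode. By (\ref{eq:rates}), we have $\sum_jT_j-\sum_jS_j=\mu(x)>0$ when a kind is chosen in Step 2, so a choice exists. The chosen kind has had a positive rate for some item of this type and mode. Hence every item of the type fits into an empty container of this kind. For the same reason, a tenant of level $i$ is opened only in mode repay-$i$, when a vacant bin of level $i$ exists.

We always have $S_j\le T_j+1$. Let $\gamma=\mu(x)q_{v(j)}(x)$ for a kind $j$ that is used. Each closed container holds measure at least $\gamma$, so there are at most $(T_j+1)/\gamma+1$ containers. Moreover, $T_j/\gamma$ is the sum of the rates. Now sum over all types and modes.
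\end{proof}

\begin{invariant}\label{inv:pool}
No pool has an unmatched host and an unmatched guest whose spaces add up to at most 1.
\end{invariant}
\begin{proof}
The later of the two would not have received a new bin.
\end{proof}

\begin{invariant}\label{inv:account}
We always have $D\ge0$. If there is a vacant bin, then $D<1$.
\end{invariant}
\begin{proof}
The first claim is clear from Step 1. A vacant bin is created only by an item in mode debt, at a time when $D<d(x)<1$. While a vacant bin exists, $D$ does not increase.
\end{proof}

\section{The algorithm \CH}

We now fix the parameters. All decimal constants in the definitions are exact. Let
\[
R=1.56,\qquad \delta=0.265,\qquad \kappa=16/11=0.56/0.385,
\]
and let $\langle x\rangle$ be $x$ rounded up to a multiple of $1/400$. A medium item has \emph{level 1} if its size is at most $5/14$, and \emph{level 2} if its size is in $(5/14,0.385]$. Table~\ref{tab:w} defines two functions $w$ and $w'$. They are used to set the rates, and later as weights.

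\begin{table}[ht]
\centering
\caption{The functions $w$ and $w'$. For fine items, $w'(x)=2w(x)-Rx$.}\label{tab:w}
\medskip
\begin{tabular}{llll}
\toprule
 & size $x$ & $w(x)$ & $w'(x)$\\
\midrule
fine & $(0,1/42]$ & $0.85x$ & $0.14x$\\
 & $(1/42,0.1325]$ & $0.985x$ & $0.41x$\\
 & $(0.1325,1/7]$ & $0.1325$ & $0.265-1.56x$\\
 & $(1/7,1/6]$ & $0.85x+0.028$ & $0.14x+0.056$\\
\midrule
small & $(1/6,1/4]$ & $x+0.005$ & $w(x)$\\
 & $(1/4,1/3]$ & $0.305$ & $w(x)$\\
\midrule
medium & $(1/3,5/14]$ & $0.85x+0.107$ & $0.14x+0.434$\\
 & $(5/14,0.385]$ & $x+0.06$ & $1/2$\\
 & $(0.385,1/2]$ & $\min\{x+0.06,\,1/2\}$ & $w(x)$\\
\bottomrule
\end{tabular}
\end{table}

The table shows that $w(x)\ge0.85x$ for fine items, that $0\le w'(x)\le w(x)$ for $x\le1/3$, and that
\begin{equation}\label{eq:w}
w(x)\le x\ \ (x\le1/7),\qquad w(x)\le1.046x\ \ (x\le1/4),\qquad w(x)\le1.22x\ \ (x\le1/3).
\end{equation}

For $x\le1/3$, let $n=q_1(x)$. Let $n'=q_\delta(x)$ for fine items and $n'=1$ for small items. Define
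\[
e(x)=\begin{cases}
\max\{0,\ 0.86-5.81x\} & \text{if } 1/7<x\le1/6,\\
\max\{0,\ 0.98-5.56x\} & \text{if } 1/6<x\le1/5,\\
\max\{0,\ 0.985-4.56x\} & \text{if } 1/5<x\le1/4,\\
0&\text{otherwise,}
\end{cases}
\]
\[
b(x)=\frac{1-n'Rx-e(x)}{n-n'},\qquad r(x)=Rx-b(x)-e(x).
\]
Note that $e(x)<0.073$ always, and $e(x)<0.03$ for fine items. For fine items we also define
\[
c(x)=Rx-b(x),\qquad \tau_i(x)=\frac{1-n'Rx}{q_{v_i}(x)}\quad(i=1,2).
\]
The price of a medium item is $d(x)=w'(x)-w(x)$. This is $0.327-0.71x$ on level 1 and $0.44-x$ on level 2. Medium items larger than $0.385$ have price 0, so their mode is always normal. The rates are given in Table~\ref{tab:rates}.

\begin{table}[ht]
\centering
\caption{The rates of \CH. All other rates are 0. The guests marked $*$ are in pool 3 with space $5/14$ for items of level 1, in pool 4 with space $0.385$ for items of level 2, and in pool 5 with space $\langle x\rangle$ for $x>0.385$.}\label{tab:rates}
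\medskip
\begin{tabular}{lllll}
\toprule
item, mode & role & space & rate & condition\\
\midrule
fine, normal & plain & $1$ & $b(x)$\\
 & guest, pool 1 & $\delta$ & $r(x)$\\
 & guest, pool 2 & $8/27$ & $e(x)$\\
\midrule
fine, repay-$i$ & guest, pool 1 & $\delta$ & $Rx$\\
 & tenant, level $i$ & $v_i$ & $\tau_i(x)$\\
\midrule
small & plain & $1$ & $b(x)$\\
 & guest, pool 3 & $1/3$ & $r(x)$\\
 & guest, pool 3 & $5/14$ & $e(x)$ & $x\le1/5$\\
 & guest, pool 5 & $\langle 2x\rangle$ & $e(x)$ & $x>1/5$\\
\midrule
medium, normal & guest & $*$ & $1-2w(x)$\\
 & host, pool 1 & $1-\delta$ & $0.1$ & $x\le0.3675$\\
 & host, pool 2 & $19/27$ & $0.1$ & $x\le19/54$\\
 & plain & $1$ & $w(x)$ minus host rates\\
\midrule
medium, debt & guest & $*$ & $1-2w'(x)$\\
 & debt, level $i$ & $1-v_i$ & $w'(x)$ & $x$ has level $i$\\
\midrule
large & host, pools 1, 2, 3 & $9/14$ & $0.22$ each & $x\le9/14$\\
 & host, pool 4 & $0.615$ & $0.17$ & $x\le0.615$\\
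 & host, pool 5 & $\langle x\rangle$ & $0.17$ & $x\le0.615$\\
 & plain & $1$ & $1$ minus host rates\\
\bottomrule
\end{tabular}
\end{table}

We check (\ref{eq:rates}). If $e(x)>0$, then $x<4/27$, $x<5/28$ or $x<0.2161$ in the three ranges, respectively. So the containers with rate $e(x)$ hold exactly two items. Since $n'=1$ whenever $e(x)>0$, the definitions give $nb(x)+n'r(x)+2e(x)=1$. For the repay modes, (\ref{eq:rates}) is the definition of $\tau_i$. Containers for medium items hold one item if they are guests and two otherwise, and containers for large items hold one item. Nonnegativity is immediate for all rates except $b$ and $r$, which are treated in Lemma~\ref{lem:small}.

In each of the pools $1,\dots,4$, every host fits with every guest. The guests in pool 5 have spaces in $(0.385,0.44]$.

\begin{lemma}\label{lem:small}
For $x\le1/3$ we have $0\le b(x)\le w(x)$ and $r(x)\ge0$. For fine items, $r(x)\ge0.59\,c(x)\ge0$.
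\end{lemma}
\begin{proof}
We omit the argument $x$. Since $n'Rx\le0.52$ and $e<0.073$, we have $b>0$. For sand,
\[
\frac bx=\frac{1-R(\delta-1/42)}{1-\delta}<0.85 .
\]

Let $1/42<x\le0.1325$. Here $nb+n'r=1$, $b+r=Rx$, and $r=(nRx-1)/(n-n')\ge0$. From $nx>1-x$ and $n'x>\delta-x$ we get
\[
x\ge(1-x)b+(\delta-x)r=(1-\delta)b+(\delta-x)Rx .
\]
For $x\le0.088$ this gives $b/x\le(1-0.177R)/0.735<0.985$. For $x>0.088$ we use $n'\ge2$ instead. Then $1\ge(n-2)b+2Rx$, so $b/x\le(1/x-3.12)/(n-2)$. If $n\le10$, this is less than $1-0.12/(n-2)\le0.985$, because $1/x<n+1$. Otherwise $n=11$, and it is less than $(11.37-3.12)/9<0.92$.

On $(0.1325,1/7]$ we have $b=(1-Rx)/6<0.1325$. On $(1/4,1/3]$ we have $b=(1-Rx)/2<0.305$. On $(1/7,1/4]$, the definition of $e$ reads $e=\max\{0,\,1-Rx-(n-1)w\}$, so $b=(1-Rx-e)/(n-1)\le w$.

If $e=0$, then $r=Rx-b>0$ by (\ref{eq:w}). If $e>0$, then $1/7<x\le1/4$, so $r+e=Rx-b\ge0.514x>0.0734>e$. If the item is also fine, then $e<0.03<0.41\cdot0.0734<0.41c$, and so $r=c-e>0.59c$.
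\end{proof}

The rates of a medium item add up to $1-w(x)$ in mode normal and to $1-w'(x)$ in mode debt. The next lemma compares these sums with its size.

\begin{lemma}\label{lem:medium}
Let $x$ be the size of a medium item, and let $E(x)=1-w(x)-Rx$.
\begin{enumerate}
\item[(a)] $E(x)\le0.1$, and $E(x)\le0$ if $x>0.3675$.
\item[(b)] $E(x)\le0.59\,d(x)$ if $x>19/54$.
\item[(c)] $1-w'(x)\le Rx$, or equivalently, $E(x)\le d(x)$.
\item[(d)] $w(x)\le w'(x)\le\kappa x$, and $1-w(x)-0.78\,d(x)\le\kappa x$ if $x>5/14$.
\end{enumerate}
\end{lemma}
\begin{proof}
On level 1, $E(x)=0.893-2.41x<0.09$. Claim (b) reads $1.9911x\ge0.70007$, which holds for $x\ge0.3517$, and $19/54>0.3518$. Claim (c) reads $1.7x\ge0.566$, which holds for $x>1/3$. For (d), note that $w'(x)\le0.484<\kappa/3$.

On level 2, $E(x)=0.94-2.56x$. This is less than $0.03$, and it is negative for $x>0.3675$. Claim (b) reads $1.97x\ge0.6804$, which holds for $x\ge0.346$. We have $1-w'(x)=w'(x)=1/2<\kappa x<Rx$. The last claim reads $(\kappa+0.22)x\ge0.5968$, which holds for $x\ge0.357$, and $5/14>0.357$.

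For $x>0.385$, all claims follow from $d(x)=0$ and $w(x)\le1-w(x)\le0.555<\kappa x$.
\end{proof}

Finally, we show that the items behind a debt container and its tenant have enough weight $w$ to pay for their bin. Let $h_1=0.189$ and $h_2=0.166$.

\begin{lemma}\label{lem:debt}
For $i=1,2$, a medium item of level $i$ satisfies $(1-h_i)w'(x)\le w(x)$, and a fine item satisfies $h_i\tau_i(x)\le w(x)$.
\end{lemma}
\begin{proof}
On level 1, the ratio $w/w'$ increases with $x$, and at $x=1/3$ it is $1171/1442>0.811$. On level 2 it is at least $2(5/14+0.06)>0.834$.

For a fine item we bound $w(x)/\tau_i(x)=q_{v_i}(x)w(x)/(1-n'Rx)$ from below. If $x\le0.115$, then $xq_v(x)\ge2v/3$ for $v\in\{\delta,v_1,v_2\}$. The ratio is then at least
\[
\frac{0.85\cdot2v_i/3}{1-2R\delta/3}>0.78\,v_i>h_i .
\]
On $(0.115,0.1325]$ we have $n'=2$, and on $(0.1325,1/7]$ and $(1/7,1/6]$ we have $n'=1$. On each of these three intervals $w(x)/(1-n'Rx)$ increases. It is therefore at least
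\[
\frac{0.985\cdot0.115}{1-0.23R}>0.176,\qquad
\frac{0.1325}{1-0.1325R}>0.167,\qquad
\frac{0.85/7+0.028}{1-R/7}>0.192,
\]
respectively. All three values exceed $h_2$, and the last exceeds $h_1$. On the first two intervals $q_{v_1}(x)=2$, which gives the claim for $i=1$ there.
\end{proof}

\section{Weights}

Let $\A$ be \CH. Fix an input $\sigma$ and consider the final packing.

\begin{definition}
Let $k$ be the smallest index of a pool that has an unmatched guest. If all guests are matched, let $k=6$.
\end{definition}

\subsection{The case $k\le4$}

Let $f(p)$ be the sum of the rates of item $p$, leaving out tenants, guests of the pools below $k$, and hosts of pool $k$. Let $\Delta(p)$ be the change in the balance caused by $p$. Thus $\Delta(p)=c(x)$ for a fine item in mode normal, $\Delta(p)=-d(x)$ for a medium item in mode normal, and $\Delta(p)=0$ otherwise. The weight of $p$ is
\[
W_k(p)=f(p)+\theta_k\Delta(p),\qquad\text{where }(\theta_1,\theta_2,\theta_3,\theta_4)=(0,\ 0.59,\ 1,\ 0.78).
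\]
The weight of a set of items is the sum of their weights.

\begin{lemma}\label{lem:k4}
If $k\le4$, then $\A(\sigma)\le W_k(\sigma)+O(1)$. For an item $p$ of size $x$, we have $W_k(p)\le Rx$ if $k\le3$, and
\[
W_4(p)\le\begin{cases}\kappa x&\text{if }x\le1/2,\\ 0.83&\text{if }1/2<x\le0.615,\\ 1&\text{if }x>0.615.\end{cases}
\]
\end{lemma}
\begin{proof}
Every tenant shares its bin with a debt container. All guests of the pools below $k$ are matched by the choice of $k$, and all hosts of pool $k$ are matched by Invariant~\ref{inv:pool}. So every bin holds a container of a kind that $f$ counts. By Lemma~\ref{lem:count}, $\A(\sigma)\le\sum_pf(p)+O(1)$. The first claim follows because $\sum_p\Delta(p)=D\ge0$. It remains to bound the weights.

\emph{Fine items.} In a repay mode, the weight is $Rx$ for $k=1$ and 0 otherwise. In mode normal, Lemma~\ref{lem:small} and (\ref{eq:w}) give
\begin{align*}
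W_1(p)&=b+r+e=Rx, & W_2(p)&=b+e+0.59c\le Rx,\\
W_3(p)&=b+c=Rx, & W_4(p)&=0.22b+0.78Rx\le1.447x<\kappa x .
\end{align*}

\emph{Small items.} The rates add up to $Rx$, which settles $k\le3$. For $k=4$ the weight is $b\le1.22x$, except on $(1/5,1/4]$, where it is $b+e\le x+0.078<1.39x$.

\emph{Medium items.} Let $k\le3$. In mode debt, the weight is at most $1-w'(x)\le Rx$ by Lemma~\ref{lem:medium}(c). In mode normal, the rates add up to $Rx+E(x)$. From this we subtract the host rate in pool $k$ and the amount $\theta_kd(x)$. The result is at most $Rx$ by Lemma~\ref{lem:medium}: use (a) for $k=1$, (a) and (b) for $k=2$, and (c) for $k=3$.

Now let $k=4$. The guests of level 1 items are not counted, so these items have weight at most $w'(x)$. An item of level 2 in mode debt has weight $1/2=w'(x)$. Any other medium item has weight $1-w(x)-0.78d(x)$. Lemma~\ref{lem:medium}(d) covers all three cases.

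\emph{Large items.} For $k\le3$, the weight is $0.78<Rx$ if $x\le9/14$, and it is $1<Rx$ otherwise. For $k=4$, the bound can be read from Table~\ref{tab:rates}.
\end{proof}

\subsection{The case $k\ge5$}\label{sec:k5}

If $k=5$, let $m\in(0.385,0.44]$ be the smallest space of an unmatched guest. If $k=6$, let $m=1/2$. Let $t=(1/2-m)/0.17$, so that $0\le t<1$. We give each container a \emph{charge}.
\begin{itemize}
\item A host of pool 5 has charge $1-t$ if its space is at most $1-m$, and 1 otherwise.
\item A guest of pool 5 has charge $t$ if its space is less than $m$, and 1 otherwise.
\item All other guests and all tenants have charge 0. All remaining containers have charge 1.
\end{itemize}
For an item of size $x\le1/2$, let $g(x)$ be its rate of guests in pool 5 multiplied by the charge of these guests. Then $g(x)=0$ unless $k=5$ and $x\in(1/5,1/4]\cup(0.385,1/2]$. We define two weighting functions by
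\begin{align*}
W(x)&=w(x)+g(x),\quad W'(x)=w'(x)+g(x) &&\text{if } x\le1/2,\\
W(x)&=W'(x)=1/2+m &&\text{if } 1/2<x\le1-m,\\
W(x)&=W'(x)=1 &&\text{if } x>1-m.
\end{align*}

\begin{lemma}\label{lem:k5}
If $k\ge5$, then $\A(\sigma)\le\max\{W(\sigma),W'(\sigma)\}+O(1)$.
\end{lemma}
\begin{proof}
Every bin has total charge at least 1. Indeed, an unmatched guest is in pool 5 and has space at least $m$. An unmatched host of pool 5 has space more than $1-m$, by Invariant~\ref{inv:pool} if $k=5$ and trivially if $k=6$. A matched pair in pool 5 has charge at least $(1-t)+t$. Every other bin holds a container of charge 1.

By Lemma~\ref{lem:count}, the total charge is bounded, up to $O(1)$, by the sum over all items of their rates multiplied by the corresponding charges. A large item contributes exactly $W(x)=W'(x)$ to this sum, since $0.17t=1/2-m$. Any other item contributes $g(x)$ and, in addition,
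\[
\begin{array}{ll}
b(x) & \text{if it is fine or small and in mode normal,}\\
0 & \text{if it is fine and in a repay mode,}\\
w(x) & \text{if it is medium and in mode normal,}\\
w'(x) & \text{if it is medium and in mode debt.}
\end{array}
\]
The last line accounts precisely for the debt containers.

\emph{Case 1: there is a vacant bin.} A fine item in mode normal has $b(x)=2b(x)-Rx+c(x)\le w'(x)+c(x)$. A medium item in mode normal has $w(x)=w'(x)-d(x)$. A small item has $b(x)\le w(x)=w'(x)$, and $w'$ is nonnegative. Hence every item $p$ contributes at most $W'(x)+\Delta(p)$. By Invariant~\ref{inv:account}, $\sum_p\Delta(p)=D<1$. So $\A(\sigma)\le W'(\sigma)+O(1)$.

\emph{Case 2: there is no vacant bin.} We count the debt containers in a different way. The number $N_i$ of debt containers of level $i$ equals the number of tenants of level $i$. Let $M_i$ be the set of level $i$ items in mode debt, and let $F_i$ be the set of items in mode repay-$i$. Lemmas~\ref{lem:count} and~\ref{lem:debt} give
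\[
N_i=(1-h_i)N_i+h_iN_i\le\sum_{M_i}(1-h_i)w'(x)+\sum_{F_i}h_i\tau_i(x)+O(1)\le\sum_{M_i\cup F_i}w(x)+O(1).
\]
Since $b(x)\le w(x)$, every item now contributes at most $W(x)$. So $\A(\sigma)\le W(\sigma)+O(1)$.
\end{proof}

\section{The offline solution}

We now bound the weight of a bin of an optimal solution. The main step concerns the items that fit beside a large item.

\begin{lemma}\label{lem:half}
Let $C$ be a set of items of total size $z<1/2$. Then $w(C)\le0.56$ and $w'(C)\le0.56$. If $C$ has an item in $(1/5,1/4]\cup(0.385,1/2]$, then both sums are at most $z+0.06$. If $C$ has two items in $(1/5,1/4]$, then both are at most $z+0.01$.
\end{lemma}
\begin{proof}
\emph{Case 1: $C$ has no medium item.} Then $w'(C)\le w(C)$. If no item exceeds $1/4$, then $w(C)\le1.046z<z+0.06$. If two items lie in $(1/5,1/4]$, the others are smaller than $1/10$, so $w(C)\le z+0.01$.

Suppose that $C$ has an item in $(1/4,1/3]$. Its weight exceeds its size by at most $0.055$. The other items have total size less than $1/4$, so at most one of them is larger than $1/7$. If there is no such item, or if it is larger than $1/6$, then $w(C)\le z+0.055+0.005$. Otherwise it has size $y\in(1/7,1/6]$, and the remaining items have total size less than $1/4-y<0.1325$. Then
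\[
w(C)\le0.305+(0.85y+0.028)+0.985(1/4-y)=0.57925-0.135y<0.56 .
\]

In the other cases $C$ has a medium item of size $x$. The set $C'$ of the remaining items has total size less than $s=1/2-x<1/6$.

\emph{Case 2: $x\le5/14$.} We claim that $w(C')\le0.85s+0.028$ and $w'(C')\le0.14s+0.056$. If $C'$ has an item larger than $1/7$, then the rest of $C'$ is sand and the claim follows from Table~\ref{tab:w}. If not, then $w(C')\le s$ and $w'(C')\le0.44s$, and the claim follows from $s<1/6$. Adding $w(x)=0.532-0.85s$ and $w'(x)=0.504-0.14s$, respectively, gives $0.56$ both times.

\emph{Case 3: $x>5/14$.} Now $s<1/7$, so $w(C)\le(x+0.06)+(z-x)=z+0.06$. If $x>0.385$, then $w'(C)\le w(C)$ and we are done. Otherwise $w'(x)=1/2$, and we need $w'(C')\le0.06$. If no item of $C'$ exceeds $0.1325$, then $w'(C')\le0.41/7<0.06$. If one does, the rest is sand of total size less than $0.011$, and
\[
w'(C')\le0.265-1.56\cdot0.1325+0.14\cdot0.011<0.06 .\qedhere
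\]
\end{proof}

\begin{lemma}\label{lem:g}
Let $k=5$. For $x\in(0.385,1/2]$ we have $g(x)\le1/2-m$. For $x\in(1/5,1/4]$ we have $g(x)\le0.275-m/2\le1/2-m$.
\end{lemma}
\begin{proof}
We may assume that $g(x)>0$. A medium item then has guest rate $0.88-2x<0.11$. If $\langle x\rangle<m$, then $g(x)\le0.11t\le1/2-m$. Otherwise $x>m-1/400$, and $g(x)<0.885-2m<1/2-m$.

An item in $(1/5,1/4]$ has rate $e(x)=0.985-4.56x<0.073$. If $\langle2x\rangle<m$, then $g(x)\le0.073t\le(1/2-m)/2$. Otherwise $2x>m-1/400$, and $g(x)\le\min\{0.073,\ 0.9907-2.28m\}$. The first term is at most $0.275-m/2$ for $m\le0.404$, and the second is at most $0.275-m/2$ for $m\ge0.404$. The final inequality of the lemma holds because $m\le0.44$.
\end{proof}

\begin{lemma}\label{lem:bin}
Let $k\ge5$, and let $B$ be a set of items of total size at most 1. Then $W(B)\le R$ and $W'(B)\le R$.
\end{lemma}
\begin{proof}
Both weights of an item of size $x\le1/2$ are at most $Rx$. Indeed, they are at most $x+0.078$ on $(1/5,1/4]$, at most $1.22x$ on the rest of $(0,1/3]$, at most $1/2$ on $(1/3,0.385]$, and at most $1-w(x)\le0.555$ on $(0.385,1/2]$. This proves the lemma if $B$ has no large item.

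Otherwise $B$ consists of a large item of size $x$ and a set $C$ of total size $z<1/2$. If $g(C)=0$, both weights of $B$ are at most $1+0.56$ by Lemma~\ref{lem:half}. If $g(C)>0$, then the items of $C$ with $g>0$ are one item in $(0.385,1/2]$, one item in $(1/5,1/4]$, or two items in $(1/5,1/4]$. By Lemmas~\ref{lem:half} and~\ref{lem:g}, both weights of $C$ are at most $z+0.06+(1/2-m)$ in the first two cases, and at most $z+0.01+2(0.275-m/2)$ in the third. Each of these bounds equals $z+0.56-m$.

If $x\le1-m$, the large item has weight $1/2+m$, and the total is at most $z+1.06<R$. If $x>1-m$, then $z<m$, and the total is at most $1+z+0.56-m<R$.
\end{proof}

\begin{theorem}\label{thm:main}
\CH{} uses at most $1.56\,\opt(\sigma)+O(1)$ bins on every input $\sigma$. Its competitive ratio is exactly $1.56$.
\end{theorem}
\begin{proof}
By Lemmas~\ref{lem:k4} and~\ref{lem:k5}, it suffices to show that each bin of an optimal solution has weight at most $R$ under the weighting functions that belong to $k$. For $k\le3$ this follows from $W_k(p)\le Rx$. For $k\ge5$ it is Lemma~\ref{lem:bin}.

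Let $k=4$. A bin without a large item has weight at most $\kappa<R$. A bin with a large item of size at most $0.615$ has weight at most $0.83+\kappa/2<R$. A bin with a larger item has weight at most $1+0.385\kappa=R$.

To see that the ratio is not smaller, consider $N$ items of size $1/4$. No hosts are opened. By Lemma~\ref{lem:count}, at most $b(1/4)N+O(1)$ bins are plain. They hold at most four items each, and all other bins hold one item. So the algorithm uses at least $(1-3b(1/4))N-O(1)=RN/4-O(1)$ bins.
\end{proof}

\section{Lower bound}

Call an online algorithm \emph{type-based} if there is a partition of $(0,1]$ into finitely many intervals $(t',t]$ with the following property: in each of its bins, the items larger than $1/7$ have total size at most 1 even after they are rounded up to the right endpoints of their intervals. This holds for every algorithm in our framework, whatever its parameters, and for every \textsc{Super Harmonic} algorithm.

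\begin{theorem}\label{thm:lb}
Every type-based online algorithm has competitive ratio at least $490/317>1.5457$.
\end{theorem}
\begin{proof}
We use the branching input and the weights of Balogh et al.~\cite{LB}. Rounding takes the place of their adaptively chosen sizes. Let $N$ be a large multiple of 84 and let $\varepsilon>0$. First, $N$ items of size $1/42-3\varepsilon$ arrive, and then $N$ items of size $1/7+\varepsilon$. The input continues in one of three ways:
\begin{enumerate}
\item $N/3$ items of size $1/2+\varepsilon$;
\item $N$ items of size $1/3+\varepsilon$, followed by $N$ items of size $1/2+\varepsilon$;
\item $7N/6$ items of size $5/14-2\varepsilon$, followed by $7N/6$ items of size $1/2+\varepsilon$.
\end{enumerate}
The input may stop after any of these seven batches. In the order listed, the optimal costs are at most
\[
N/42,\quad N/6,\quad N/3,\quad N/2,\quad N,\quad 7N/12,\quad 7N/6,
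\]
which add up to $317N/84$. For the first five inputs, spread each batch evenly over the bins. For the last two, group each item of size $5/14-2\varepsilon$ with one item of the second batch or six items of the first. Each group has size at most $1/2-\varepsilon$.

Choose $\varepsilon$ so small that every set of these items that fits into a bin also fits for $\varepsilon=0$, and that $5/14-2\varepsilon$ is rounded up to at least $5/14$. Then the algorithm never packs two items of size $5/14-2\varepsilon$ with two items of size $1/7+\varepsilon$.

Give weight $1/6$ to the items of the first batch and weight 1 to all others. The seven batches have total weight $35N/6$. The \emph{value} of a bin of the algorithm is the total weight that it receives over all continuations, each item being counted once. A bin opened by a large item has value 1, and a bin opened by a medium item has value at most 2.

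Consider a bin that holds weight $u>0$ after the second batch. For $\varepsilon=0$ its load is $u/7$. Over the three continuations together, it receives at most $5$, $4$, $3$, $2$ or $0$ further items if $u$ lies in $(0,2]$, $(2,7/3]$, $(7/3,7/2]$, $(7/2,14/3]$ or $(14/3,7]$, respectively. So its value is at most 7. If it was opened in the second batch, then $u\in\{1,\dots,6\}$, and for $u=2$ it receives at most one item in the third continuation. Its value is then at most 6.

A bin opened in the first batch, in the second batch, by a medium item or by a large item is counted in the cost of 7, 6, 2 or 1 of the seven inputs, respectively. Hence the seven costs of the algorithm add up to at least $35N/6$. On one of the inputs, its ratio is at least $(35/6)/(317/84)=490/317$. All seven optimal costs tend to infinity with $N$.
\end{proof}

The best ratio of a type-based algorithm therefore lies between $1.5457$ and $1.56$. In particular, an algorithm that attains the general lower bound of $1.54278$, if there is one, cannot be type-based.

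\end{document}
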